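\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{geometry}
\usepackage{microtype}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rd}{\mathbb{R}^d}
\newcommand{\rdd}{\mathbb{R}^{2d}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
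\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\defi}{def}

\title{A Faber--Krahn inequality for the Cohen class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal signals and the optimal domains in the $L^p$ concentration problem for Cohen's class distributions with a passive window, that is, a positive compact operator which is diagonal in the Hermite basis and has nonincreasing eigenvalues. This family contains the Hermite multitaper spectrograms, for which the methods used for the Gaussian window give no sharp bound. In every dimension and for all $1\le p<\infty$, the concentration on sets of given measure is maximal only for time-frequency shifts of the Gaussian, and for isotropic windows the optimal sets are balls. We prove the corresponding Wehrl-type inequality for all convex functionals and all density operators, and a stability estimate with the optimal exponent. We also show that the Gaussian is the only optimizer on every complete Reinhardt domain of finite measure. All these results follow from one identity of quantum harmonic analysis: when the signal evolves by the quantum attenuator and the window by a Poisson semigroup, the mixed derivative of the concentration has a sign. The isoperimetric inequality is not used.
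\end{abstract}

\subjclass[2020]{42B10, 81S30, 49Q10, 49R05, 94A12}
\keywords{Time-frequency concentration, Faber--Krahn inequality, Cohen's class, quantum harmonic analysis, multitaper spectrogram, Wehrl entropy}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Optimal concentration in the Cohen class}
A quadratic time-frequency distribution spreads the energy of a signal $f\in L^2(\rd)$ over phase space, and the uncertainty principle limits how much of it a small region can hold. The distributions that are covariant under the time-frequency shifts
\[ \pi(z)f(y)=e^{2\pi i\xi\cdot y}f(y-x),\qquad z=(x,\xi)\in\rdd, \]
form the \emph{Cohen class} \cite{Cohen,Grochenig}. In quantum harmonic analysis (QHA) \cite{Werner,LS19} each of them is described by an operator $S$, called its \emph{window}:
\[ Q_Sf(z)=\langle\alpha_z(S)f,f\rangle,\qquad \alpha_z(S)=\pi(z)S\pi(z)^*. \]
For example, the rank-one window $g\otimes g$ gives the spectrogram $|V_gf|^2$, where $V_gf(z)=\langle f,\pi(z)g\rangle$, and a multiple of the parity operator gives the Wigner distribution $Wf$.

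For $1\le p<\infty$ and $\Omega\subset\rdd$ of finite positive measure, the concentration problem for $Q_S$ is
\begin{equation}\label{eq:problem}
\Lambda_{p,\Omega}(S)\coloneqq\sup_{\|f\|_{L^2}=1}\|Q_Sf\|_{L^p(\Omega)}.
\end{equation}
Svela and Trapasso \cite{ST} proved that the supremum is attained whenever $S$ is compact, following existence theorems for the ambiguity function \cite{NRT} and for the Wigner and Born--Jordan distributions \cite{SST1,SST2}. These results leave two basic questions open. Which signals are optimal? And which sets of a given measure make $\Lambda_{p,\Omega}(S)$ largest?

Both have a complete answer for the spectrogram with the Gaussian window $\phi_0(y)=2^{d/4}e^{-\pi|y|^2}$. The Faber--Krahn inequality of Nicola and Tilli \cite{NT}, conjectured in \cite{AS}, says that the optimal sets are balls and that the optimal signals are shifted Gaussians. It is equivalent to the extension of Lieb's bound on the Wehrl entropy \cite{Lieb78} to all convex functionals \cite{LiebSolovej,Frank}, and its sharp quantitative form was found in \cite{GGRT,FNT}. The inequality passes to windows obtained from $\phi_0\otimes\phi_0$ by adding suitable noise, either through Riesz's rearrangement inequality or through the majorization theorem for Gaussian channels \cite{GHM}. More recently, Abreu \cite{Abreu} used a theorem of De Palma \cite{DePalma} to treat sums of eigenvalues, again with the Gaussian window. For the ambiguity function, Nicola \cite{Nicola} identified the optimizers in the case where $p=2$ and $\Omega$ is a centered ball.

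The shape optimization results above all depend on the window being Gaussian, or a mixture of Gaussians. As pointed out in \cite{ST}, the complex analysis behind \cite{NT} does not easily carry over to other members of the Cohen class. The purpose of this paper is to answer both questions for an infinite-dimensional cone of windows, by a different method.

\subsection{Passive windows}
Let $\phi_k$, $k\in\N_0^d$, be the Hermite functions, and let $e_1,\dots,e_d$ be the coordinate vectors.

\begin{definition}\label{def:passive}
An operator $S\neq0$ is \emph{passive} if
\[ S=\sum_{k\in\N_0^d}s_k\,\phi_k\otimes\phi_k,\qquad s_k\ge s_{k+e_j}\ge0\ \text{ for all }k,j,\qquad \lim_{|k|\to\infty}s_k=0. \]
It is \emph{isotropic} if $s_k$ depends only on $|k|=k_1+\dots+k_d$.
\end{definition}

The name is borrowed from quantum thermodynamics \cite{PW,DTG}. In dimension one the condition simply means that the eigenvalues decrease to zero along the Hermite basis. The corresponding distributions are the \emph{Hermite multitaper spectrograms}
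\[ Q_Sf=\sum_k s_k|V_{\phi_k}f|^2, \]
which are a standard tool in the estimation of time-varying spectra \cite{BB,XF}. Up to a symplectic change of coordinates, they include every nonnegative Gaussian smoothing of the Wigner distribution. They also include the Gaussian spectrogram smoothed by a radially decreasing kernel; see Section~\ref{sec:examples}.

The model case is the projection
\[ \Pi_n\coloneqq\sum_{|k|\le n}\phi_k\otimes\phi_k, \]
since every isotropic passive window is a positive combination of the $\Pi_n$. For $n\ge1$ this window is not a mixture of shifts of $\Pi_0=\phi_0\otimes\phi_0$: such a mixture can annihilate all the $\phi_k$ with $|k|>n$ only if it is a multiple of $\Pi_0$. Moreover, the argument of \cite{NT} rests on a lower bound for $\Delta\log Q_{\Pi_0}f$ by a constant, which the Gaussian attains at every point, whereas $\Delta\log Q_{\Pi_n}\phi_0$ is not constant for $n\geq 1$.

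To describe the optimal sets, put $r_j=\pi(x_j^2+\xi_j^2)$ and $r=r(z)=(r_1,\dots,r_d)$, so that $|r|\coloneqq r_1+\dots+r_d=\pi|z|^2$. The distribution of the Gaussian is
\begin{equation}\label{eq:profile}
q_S(z)\coloneqq Q_S\phi_0(z)=e^{-|r|}\sum_k s_k\frac{r^k}{k!}.
\end{equation}
For each $0<m<\infty$ it has exactly one superlevel set $\Omega_m=\{q_S>\tau\}$ of measure $m$. When $S$ is isotropic, $\Omega_m$ is the centered ball of measure $m$ (Lemma~\ref{lem:profile}).

\subsection{Main results}
Our first theorem solves the shape optimization problem.

\begin{theorem}[Faber--Krahn inequality]\label{thm:FK}
Let $S$ be passive, $1\le p<\infty$ and $0<m<\infty$. If $|\Omega|=m$ and $\|f\|_{L^2}=1$, then
\begin{equation}\label{eq:FK}
\|Q_Sf\|_{L^p(\Omega)}\le\|q_S\|_{L^p(\Omega_m)}.
\end{equation}
Equality holds if and only if, for some $z_0\in\rdd$, the function $f$ is a multiple of $\pi(z_0)\phi_0$ and $\Omega=z_0+\Omega_m$ up to a null set. In particular, if $S$ is isotropic, the maximizers of $\Lambda_{p,\Omega}(S)$ among sets of measure $m$ are exactly the balls.
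\end{theorem}

For instance, taking $d=p=1$ and $S=\Pi_n$ we obtain the sharp bound
\begin{equation}\label{eq:multitaper}
\sum_{k=0}^n\int_\Omega|V_{\phi_k}f(z)|^2\dd z\le\Big(n+1-e^{-|\Omega|}\sum_{k=0}^n(n+1-k)\frac{|\Omega|^k}{k!}\Big)\|f\|_{L^2}^2,
\end{equation}
whose case $n=0$ is the Nicola--Tilli inequality. The same constant appears in \cite{Abreu}, where $f=\phi_0$ is fixed and $\phi_0,\dots,\phi_n$ are replaced by an arbitrary orthonormal system. In \eqref{eq:multitaper} the system is fixed and $f$ is arbitrary. Since $|V_{\phi_k}f(z)|=|V_f\phi_k(-z)|$, one may also regard $f$ as an arbitrary analysis window.

The result extends to the set $\D$ of density operators, that is, positive operators of trace one. Here $Q_Sf$ is replaced by the operator convolution $T\star S(z)=\tr(T\alpha_z(S))$, the generalized Husimi function of \cite{KS}.

\begin{theorem}[Convex functionals]\label{thm:convex}
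Let $S$ be passive and let $\Phi\colon[0,s_0]\to\R$ be convex and continuous, with $\Phi(0)=0$. Assume that $\Phi$ is nondecreasing or that $S$ is trace class. Then, for all $T\in\D$,
\begin{equation}\label{eq:convex}
\int_{\rdd}\Phi(T\star S)\dd z\le\int_{\rdd}\Phi(q_S)\dd z.
\end{equation}
If $\Phi$ is not linear and the right-hand side is finite, equality holds if and only if $T=\alpha_{z_0}(\Pi_0)$ for some $z_0\in\rdd$.
\end{theorem}

The choices $\Phi(v)=v^p$ and $\Phi(v)=v\log v$ give the sharp global $L^p$ bound and the minimal Wehrl-type entropy for these distributions. Theorem~\ref{thm:FK} will be obtained from the following quantitative statement, in which neither exponent $2$ can be lowered (Remark~\ref{rem:sharp}).

\begin{theorem}[Stability]\label{thm:stability}
Let $S$ be passive, $1\le p<\infty$ and $0<m<\infty$. There is $C=C(S,p,m)$ such that, for every $T\in\D$ and every $\Omega$ with $|\Omega|=m$, one can find $z_0\in\rdd$ with
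\[ \|T-\alpha_{z_0}(\Pi_0)\|_{\cS^1}^2+|\Omega\,\triangle\,(z_0+\Omega_m)|^2\le C\Big(\|q_S\|_{L^p(\Omega_m)}^p-\|T\star S\|_{L^p(\Omega)}^p\Big). \]
\end{theorem}

Finally, we solve \eqref{eq:problem} on prescribed domains that need not be level sets of $q_S$. We call a measurable set $\Omega\subset\rdd$ a \emph{complete Reinhardt domain} if $z'\in\Omega$ whenever $z\in\Omega$ and $r_j(z')\le r_j(z)$ for all $j$. Centered balls, polydiscs and the ellipsoids $\{\sum_jc_jr_j<1\}$ are examples.

\begin{theorem}[Prescribed domains]\label{thm:Reinhardt}
Let $S$ be passive, $1\le p<\infty$, and let $\Omega$ be a complete Reinhardt domain with $0<|\Omega|<\infty$. There is $c=c(S,p,\Omega)>0$ such that
\[ \|T\star S\|_{L^p(\Omega)}^p\le\|q_S\|_{L^p(\Omega)}^p-c\,\big(1-\langle T\phi_0,\phi_0\rangle\big),\qquad T\in\D. \]
Hence $\Lambda_{p,\Omega}(S)=\|q_S\|_{L^p(\Omega)}$, and the only optimizers are the unimodular multiples of $\phi_0$.
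\end{theorem}

For $p=1$ this is an eigenvalue problem, which can be diagonalized \cite{Daubechies,Svela}. The content of the theorem lies in the nonlinear range $p>1$.

Let us explain the proof. We deform $T$ into $\Pi_0$ along the quantum attenuator $t\mapsto T_t$, a semigroup that is widely used in the theory of bosonic channels \cite{GHM,DTG}. We would like $\int\Phi(T_t\star S)$ to increase, but its derivative has no evident sign. We therefore deform the window as well, moving its eigenvalues down the Hermite ladder by a Poisson process. In dimension one this gives a family $S^\lambda$ joining $S$ to $0$, and we find that
\[ -\frac{\partial^2}{\partial\lambda\,\partial t}\int_{\R^2}\Phi(T_t\star S^\lambda)\dd z=\int_{\R^2}\Phi''(T_t\star S^\lambda)\,\big(UZ-|Y|^2\big)\dd z. \]
Because $S$ is passive, $UZ-|Y|^2$ is a Gram determinant, and so it is nonnegative. Integrating over $t$ and $\lambda$ gives an exact formula for the deficit in \eqref{eq:convex}. To our knowledge, the second flow and this identity are new. For $S=\Pi_0$ they give proofs of the results of \cite{NT,GGRT,FNT} in which no isoperimetric inequality appears, although we do not track the stability constants. From \cite{GGRT,FNT} we take the idea of measuring the distance from the Gaussians by the maximum of the Husimi function.

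Section~\ref{sec:prelim} collects the notation and the basic differential identities. The deficit formula is proved in Section~\ref{sec:flow}. Theorems~\ref{thm:FK}--\ref{thm:stability} are proved in Section~\ref{sec:FK}, and Theorem~\ref{thm:Reinhardt} in Section~\ref{sec:Reinhardt}. Section~\ref{sec:examples} contains applications and discusses the windows that are not covered, among them the Wigner window.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Inner products are linear in the first entry, and $(f\otimes g)h=\langle h,g\rangle f$. We write $\|\cdot\|_\cB$ for the operator norm, $\|\cdot\|_{\cS^1}$ for the trace norm, $\mathscr S$ for the Schwartz class on $\rd$, and $v_+=\max\{v,0\}$. All sets are assumed to be measurable.

On phase space we use the complex coordinates and the Wirtinger derivatives
\[ \zeta_j=\sqrt\pi\,(x_j+i\xi_j),\qquad \partial_j=\frac{\partial}{\partial\zeta_j}. \]
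Thus $r_j=|\zeta_j|^2$ and $\partial_jr_j=\bar\zeta_j$. The map $z\mapsto r(z)$ carries Lebesgue measure on $\rdd$ to Lebesgue measure on $[0,\infty)^d$.

We denote by $\cH_L$ the range of $\Pi_L$, and by $\D_L$ the set of density operators with range in $\cH_L$. Every $T\in\D$ is the limit in $\cS^1$ of the operators $\Pi_LT\Pi_L/\tr(\Pi_LT)\in\D_L$.

\subsection{Quantum harmonic analysis}
We call a bounded operator \emph{diagonal} if it is diagonal in the Hermite basis. Diagonal operators commute with parity, so Werner's convolution \cite{Werner} of a trace class operator $T$ with a diagonal operator $S$ is
\[ T\star S(z)=\tr\big(T\alpha_z(S)\big). \]
In particular $(f\otimes f)\star S=Q_Sf$. The function $T\star S$ is continuous and satisfies
\begin{equation}\label{eq:young}
\|T\star S\|_{L^\infty}\le\|T\|_{\cS^1}\|S\|_\cB,\qquad \alpha_{z_0}(T)\star S=(T\star S)(\cdot-z_0).
\end{equation}
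It vanishes at infinity if $S$ is compact. If $T,S\ge0$, then $T\star S\ge0$, and Moyal's identity gives $\int T\star S\dd z=\tr(T)\tr(S)$, possibly with the value $+\infty$.

For $T\in\D$ we set
\[ M(T)\coloneqq\max_{z\in\rdd}T\star\Pi_0(z)\in(0,1]. \]
By \eqref{eq:young}, $M$ is $1$-Lipschitz in the trace norm. Unit vectors satisfy $\|f\otimes f-g\otimes g\|_{\cS^1}=2\|f\otimes f-g\otimes g\|_\cB=2(1-|\langle f,g\rangle|^2)^{1/2}$. Using the spectral decomposition of $T$ and the concavity of the square root, we obtain
\begin{equation}\label{eq:fidelity}
\|T-\alpha_z(\Pi_0)\|_{\cS^1}\le2\big(1-T\star\Pi_0(z)\big)^{1/2}.
\end{equation}
The same formula for the operator norm gives
\begin{equation}\label{eq:lip}
|T\star\Pi_0(z)-T\star\Pi_0(z')|\le\big(1-e^{-\pi|z-z'|^2}\big)^{1/2}\le\sqrt\pi\,|z-z'|.
\end{equation}

\subsection{Ladder operators}
The annihilation operators $a_j=\sqrt\pi\,\big(y_j+\frac1{2\pi}\frac{\partial}{\partial y_j}\big)$ act on $\mathscr S$ and satisfy
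\[ a_j\phi_k=\sqrt{k_j}\,\phi_{k-e_j},\qquad a_j^*\phi_k=\sqrt{k_j+1}\,\phi_{k+e_j},\qquad \alpha_z(a_j^*)=a_j^*-\bar\zeta_j. \]
Up to a unimodular factor, $\pi(z)$ equals $\exp\sum_j(\zeta_ja_j^*-\bar\zeta_ja_j)$, and $\pi(z)\phi_0$ equals $e^{-|r|/2}\sum_k\zeta^k\phi_k/\sqrt{k!}$; see \cite{Folland,Grochenig}. The second formula gives \eqref{eq:profile}. The first, together with $\alpha_{z+h}=\alpha_h\alpha_z$, shows that for bounded $S$ and $f,g\in\mathscr S$ the function $\langle\alpha_z(S)f,g\rangle$ is smooth, with
\begin{equation}\label{eq:commutator}
\partial_j\langle\alpha_z(S)f,g\rangle=\langle\alpha_z(S)f,a_jg\rangle-\langle\alpha_z(S)a_j^*f,g\rangle.
\end{equation}

For a diagonal operator $S$ with eigenvalues $s_k$ we define
\[ \delta_jS\coloneqq\sum_k(s_k-s_{k+e_j})\,\phi_k\otimes\phi_k. \]
If $S$ is passive, then $\delta_jS\ge0$ for all $j$. Note that $\delta_j\Pi_0=\Pi_0$. For operators $T$ on $\cH_L$, extended by zero to $L^2(\rd)$, we also define
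\[ \cL_jT\coloneqq a_jTa_j^*-\tfrac12\big(a_j^*a_jT+Ta_j^*a_j\big). \]
This is again an operator on $\cH_L$, because $a_j$ and $a_j^*a_j$ map $\cH_L$ into itself.

\begin{lemma}\label{lem:structure}
Let $S$ be diagonal and self-adjoint, $T\in\D_L$ and $1\le j\le d$. Set
\begin{equation}\label{eq:five}
\begin{gathered}
Q=T\star S,\qquad X=(a_jT)\star S,\\
U=T\star\delta_jS,\qquad Y=(a_jT)\star\delta_jS,\qquad Z=(a_jTa_j^*)\star\delta_jS.
\end{gathered}
\end{equation}
These functions are smooth, and
\begin{equation}\label{eq:structure}
\partial_jQ=\overline Y-\bar\zeta_jU,\qquad \partial_jX=Z-\bar\zeta_jY,\qquad (\cL_jT)\star S=\re\partial_jX.
\end{equation}
If $\delta_jS\ge0$, then $U\ge0$, $Z\ge0$ and $UZ\ge|Y|^2$.
\end{lemma}

\begin{proof}
Write $T=\sum_\nu f_\nu\otimes f_\nu$ with finitely many $f_\nu\in\cH_L$, and put $S_z=\alpha_z(S)$, $R_z=\alpha_z(\delta_jS)$. Then
\[ U=\sum_\nu\langle R_zf_\nu,f_\nu\rangle,\qquad Y=\sum_\nu\langle R_za_jf_\nu,f_\nu\rangle,\qquad Z=\sum_\nu\langle R_za_jf_\nu,a_jf_\nu\rangle, \]
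and the last assertion is the Cauchy--Schwarz inequality.

Diagonal operators preserve $\mathscr S$, and testing on the $\phi_k$ shows that $a_j^*S-Sa_j^*=a_j^*\,\delta_jS$ on $\mathscr S$. Applying $\alpha_z$ we get $a_j^*S_z-S_za_j^*=(a_j^*-\bar\zeta_j)R_z$. Hence \eqref{eq:commutator} becomes
\[ \partial_j\langle S_zf,g\rangle=\langle R_zf,a_jg\rangle-\bar\zeta_j\langle R_zf,g\rangle. \]
The choices $(f,g)=(f_\nu,f_\nu)$ and $(f,g)=(a_jf_\nu,f_\nu)$, summed over $\nu$, give the first two identities. For the third, we use \eqref{eq:commutator} directly:
\[ (\cL_jT)\star S=\re\sum_\nu\big(\langle S_za_jf_\nu,a_jf_\nu\rangle-\langle S_za_j^*a_jf_\nu,f_\nu\rangle\big)=\re\partial_jX.\qedhere \]
\end{proof}

We end this section with the properties of $q_S$ that we need.

\begin{lemma}\label{lem:profile}
Let $S$ be passive. Then $q_S$ is smooth, positive and vanishes at infinity. Moreover, $\partial q_S/\partial r_j<0$ wherever $r_j>0$. Consequently, $q_S$ has its maximum $s_0$ at the origin and no other critical point, and $\tau\mapsto|\{q_S>\tau\}|$ is a decreasing bijection from $(0,s_0)$ onto $(0,\infty)$. If $S$ is isotropic, the sets $\{q_S>\tau\}$ are centered balls.
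\end{lemma}

\begin{proof}
The first assertion holds because $S$ is compact and $s_0>0$. Differentiating \eqref{eq:profile} gives
\[ \frac{\partial q_S}{\partial r_j}=-e^{-|r|}\sum_k(s_k-s_{k+e_j})\frac{r^k}{k!}. \]
All terms of the sum are nonnegative. Since $s_0>0$ and $s_{le_j}\to0$, some term with $k=le_j$ is positive when $r_j>0$. Thus $z\cdot\nabla q_S<0$ for $z\ne0$, which implies the statements on critical points and level sets. In the isotropic case $q_S$ depends only on $|r|=\pi|z|^2$, because $\sum_{|k|=n}r^k/k!=|r|^n/n!$.
\end{proof}

\section{A monotonicity formula}\label{sec:flow}

\subsection{Two semigroups}
Let $\cL=\sum_j\cL_j$ and $N=\sum_ja_j^*a_j$. For $T\in\D_L$, the \emph{quantum attenuator} is the finite-dimensional linear flow
\[ T_t\coloneqq e^{t\cL}T,\qquad t\ge0. \]
The generator $\cL$ is the sum of $T\mapsto\sum_ja_jTa_j^*$ and $T\mapsto-\frac12(NT+TN)$. Each of these generates a positivity preserving semigroup, so $T_t\ge0$ by the Lie product formula. Moreover, $\tr(\cL T)=0$ and $\tr(N\cL T)=-\tr(NT)$. Hence $T_t\in\D_L$ and $1-\langle T_t\phi_0,\phi_0\rangle\le\tr(NT_t)=e^{-t}\tr(NT)$. By \eqref{eq:fidelity},
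\begin{equation}\label{eq:limit}
T_t\to\Pi_0\quad\text{in }\cS^1\text{ as }t\to\infty.
\end{equation}

The second semigroup acts on the window. For passive $S$, $1\le j\le d$ and $\lambda\ge0$, let
\[ S^{j,\lambda}\coloneqq e^{-\lambda\delta_j}S=\sum_k\Big(e^{-\lambda}\sum_{l=0}^\infty\frac{\lambda^l}{l!}\,s_{k+le_j}\Big)\phi_k\otimes\phi_k. \]
Since $\delta_j$ is bounded on the space of diagonal operators, this family is smooth in the operator norm. The explicit formula shows that $S^{j,\lambda}$ is passive, and
\begin{equation}\label{eq:poisson}
0\le S^{j,\lambda}\le S,\qquad \frac{\mathrm d}{\mathrm d\lambda}S^{j,\lambda}=-\delta_jS^{j,\lambda}.
\end{equation}
Let $\gamma_j(\lambda)=\langle S^{j,\lambda}\phi_0,\phi_0\rangle$ be its largest eigenvalue. Then
\begin{equation}\label{eq:gamma}
\gamma_j(\lambda)\,\Pi_0\le S^{j,\lambda}\le\gamma_j(\lambda)\,\Id,\qquad \delta_jS^{j,\lambda}\ge|\gamma_j'(\lambda)|\,\Pi_0.
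\end{equation}
The number $\gamma_j(\lambda)$ is the value of $q_S$ at $r=\lambda e_j$. By Lemma~\ref{lem:profile}, $\gamma_j$ is positive and decreases from $s_0$ to $0$, with $\gamma_j'(\lambda)<0$ for all $\lambda>0$.

\subsection{The deficit formula}
The following identity is the core of the paper. The weight $w$ is needed only in Section~\ref{sec:Reinhardt}.

\begin{prop}\label{prop:formula}
Let $S$ be passive and $T\in\D_L$. Let $\Phi\in C^\infty(\R)$ be convex and vanish on $(-\infty,\varepsilon]$ for some $\varepsilon>0$. Let $w\ge0$ be smooth on $[0,\infty)^d$, with $w_j\coloneqq\partial w/\partial r_j\le0$ for all $j$. Then
\[ I(t)\coloneqq\int_{\rdd}w(r)\,\Phi(T_t\star S)\dd z \]
is nondecreasing, and
\begin{equation}\label{eq:formula}
\int_{\rdd}w(r)\big(\Phi(q_S)-\Phi(T\star S)\big)\dd z=\sum_{j=1}^d\int_0^\infty\!\!\int_0^\infty\!\!\int_{\rdd}\big(A_j+B_j\big)\dd z\dd\lambda\dd t,
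\end{equation}
where
\[ A_j=w(r+\lambda e_j)\,\Phi''(Q)\,\big(UZ-|Y|^2\big)\ge0,\qquad B_j=-w_j(r+\lambda e_j)\,\Phi'(Q)\,Z\ge0. \]
Here $Q,U,Y,Z$ are the functions \eqref{eq:five} associated with $j$ and with the pair $(T_t,S^{j,\lambda})$.
\end{prop}

\begin{proof}
We have $0\le Q\le\Pi_L\star S$, and the latter function vanishes at infinity. Hence $\Phi(Q)$, $\Phi'(Q)$ and $\Phi''(Q)$ vanish outside a compact subset of $\rdd$ that does not depend on $t$, $\lambda$ or $j$. All the functions involved are smooth in $(t,\lambda,z)$, so we may differentiate under the integral sign and integrate by parts.

\medskip
\noindent\textbf{Step 1.} \emph{The derivative in $t$.} With $X=(a_jT_t)\star S^{j,\lambda}$, define
\[ F_j(t,\lambda)\coloneqq\re\int_{\rdd}w(r+\lambda e_j)\,\Phi'(Q)\,\partial_jX\dd z. \]
The third identity in \eqref{eq:structure} gives $I'(t)=\sum_jF_j(t,0)$. By \eqref{eq:gamma} we have $Q\le\gamma_j(\lambda)$, so $F_j(t,\lambda)=0$ for large $\lambda$. Therefore
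\begin{equation}\label{eq:Iprime}
I'(t)=-\sum_{j=1}^d\int_0^\infty\frac{\partial F_j}{\partial\lambda}(t,\lambda)\dd\lambda.
\end{equation}

\noindent\textbf{Step 2.} \emph{The derivative in $\lambda$.} In this step $w,w_j$ are evaluated at $r+\lambda e_j$, and $\Phi',\Phi''$ at $Q$. By \eqref{eq:poisson} we have $\partial Q/\partial\lambda=-U$ and $\partial X/\partial\lambda=-Y$. Thus
\[ -\frac{\partial F_j}{\partial\lambda}=\re\int_{\rdd}\big(w\Phi''\,U\,\partial_jX+w\Phi'\,\partial_jY-w_j\Phi'\,\partial_jX\big)\dd z. \]
We integrate the middle term by parts, using $\partial_j(w\Phi')=w\Phi''\,\partial_jQ+\bar\zeta_jw_j\Phi'$. This gives
\[ -\frac{\partial F_j}{\partial\lambda}=\re\int_{\rdd}\Big(w\Phi''\,\big(U\,\partial_jX-Y\,\partial_jQ\big)-w_j\Phi'\,\big(\partial_jX+\bar\zeta_jY\big)\Big)\dd z. \]
By the first two identities in \eqref{eq:structure}, the coordinate $\bar\zeta_j$ cancels in both brackets:
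\[ U\,\partial_jX-Y\,\partial_jQ=UZ-|Y|^2,\qquad \partial_jX+\bar\zeta_jY=Z. \]
Hence $-\partial F_j/\partial\lambda=\int(A_j+B_j)\dd z$.

\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.} Since $\delta_jS^{j,\lambda}\ge0$ and $\Phi',\Phi''\ge0$, Lemma~\ref{lem:structure} shows that $A_j,B_j\ge0$. So $I'\ge0$ by \eqref{eq:Iprime}. By \eqref{eq:young} and \eqref{eq:limit}, $I(t)\to\int w(r)\Phi(q_S)\dd z$ as $t\to\infty$. Integrating \eqref{eq:Iprime} over $t$ gives \eqref{eq:formula}.
\end{proof}

\section{The Faber--Krahn inequality and its stability}\label{sec:FK}

The inequalities \eqref{eq:FK} and \eqref{eq:convex} follow from the sign of the right-hand side of \eqref{eq:formula}. To obtain the equality cases and stability at the same time, we bound this right-hand side below by the total growth of $M(T_t)$.

\subsection{The Husimi function along the flow}
For $T\in\D_L$ we write
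\[ u=T_t\star\Pi_0,\qquad Y_j^0=(a_jT_t)\star\Pi_0,\qquad Z_j^0=(a_jT_ta_j^*)\star\Pi_0,\qquad \Gamma_j=uZ_j^0-|Y_j^0|^2. \]
These are functions of $(t,z)$, with $0\le u\le1$ and $\Gamma_j\ge0$. Lemma~\ref{lem:structure} with $S=\Pi_0$ gives
\begin{equation}\label{eq:husimi}
\partial_ju=\overline{Y_j^0}-\bar\zeta_ju,\qquad \frac{\partial u}{\partial t}=\sum_j\big(Z_j^0-\re(\bar\zeta_jY_j^0)\big).
\end{equation}

\begin{lemma}\label{lem:max}
The function $\mu(t)=M(T_t)$ is locally Lipschitz and nondecreasing, and tends to $1$ as $t\to\infty$. For almost every $t$, and every point $z_t$ at which $u(t,\cdot)$ is maximal,
\[ \mu(t)\mu'(t)=\sum_j\Gamma_j(t,z_t). \]
\end{lemma}

\begin{proof}
Since $M$ is Lipschitz and $T_t$ is smooth, $\mu$ is locally Lipschitz, and $\mu(t)\to1$ by \eqref{eq:limit}. Suppose that $\mu$ is differentiable at $t>0$. The nonnegative function $t'\mapsto\mu(t')-u(t',z_t)$ vanishes at $t$, so $\mu'(t)=\frac{\partial u}{\partial t}(t,z_t)$. At $z_t$ we have $\partial_ju=0$, that is, $\bar\zeta_j=\overline{Y_j^0}/u$. The second identity in \eqref{eq:husimi} then gives $\mu'=\sum_j\Gamma_j/u\ge0$.
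\end{proof}

\begin{lemma}\label{lem:mean}
Let $K\subset\rdd$ be a bounded set that is invariant under rotations of each coordinate $\zeta_j$. For all $t\ge0$ and $z_0\in\rdd$,
\[ \int_{z_0+K}Z_j^0\dd z\ge Z_j^0(t,z_0)\int_Ke^{-\pi|z|^2}\dd z,\qquad \int_{z_0+K}\Gamma_j\dd z\ge\Gamma_j(t,z_0)\int_Ke^{-2\pi|z|^2}\dd z. \]
\end{lemma}

\begin{proof}
Write $T_t=\sum_\nu f_\nu\otimes f_\nu$ with $f_\nu\in\cH_L$, and $V=V_{\phi_0}$. Then $Z_j^0=\sum_\nu|V(a_jf_\nu)|^2$, and Lagrange's identity gives
\[ \Gamma_j=\sum_{\nu<\nu'}\big|Vf_\nu\cdot V(a_jf_{\nu'})-Vf_{\nu'}\cdot V(a_jf_\nu)\big|^2. \]
For $f\in\cH_L$, the function $\overline{Vf}$ is $e^{-|\zeta|^2/2}$ times a polynomial in $\zeta$, up to a unimodular factor independent of $f$. So both $Z_j^0$ and $\Gamma_j$ have the form $h=e^{-b|\zeta|^2}\sum_i|H_i(\zeta)|^2$ with finitely many polynomials $H_i$, where $b=1$ and $b=2$ respectively. If $\zeta^0$ denotes the complex coordinate of $z_0$, then
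\[ e^{b|\zeta|^2}h(z_0+z)=e^{-b|\zeta^0|^2}\sum_i\big|H_i(\zeta^0+\zeta)\,e^{-b\,\overline{\zeta^0}\cdot\zeta}\big|^2. \]
This is a sum of squared moduli of entire functions of $\zeta$. Its mean over every torus $\{r=\mathrm{const}\}$ is thus at least its value $h(z_0)$ at the origin. Multiplying by $e^{-b|\zeta|^2}$ and integrating over $K$ proves the claim.
\end{proof}

\subsection{A lower bound for the deficit}
For passive $S$, $T\in\D$ and $\tau>0$, set
\[ \defi_\tau(T)\coloneqq\int_{\rdd}(q_S-\tau)_+\dd z-\int_{\rdd}(T\star S-\tau)_+\dd z. \]
Both integrals are finite, and both vanish if $\tau\ge s_0$.

\begin{prop}\label{prop:hinge}
For every $\tau\in(0,s_0)$ there is $c_\tau=c_\tau(S)>0$ such that
\[ \defi_\tau(T)\ge c_\tau\big(1-M(T)\big),\qquad T\in\D. \]
\end{prop}

\begin{proof}
By \eqref{eq:young}, Fatou's lemma and the continuity of $M$, it suffices to consider $T\in\D_L$, provided that the constant does not depend on $L$.

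Fix $u_0\in(\tau/s_0,1)$ and $\varepsilon_0\in(0,\tau)$ with $\tau+\varepsilon_0<u_0s_0$. The sets
\[ J_j=\{\lambda\ge0:\ \tau-\varepsilon_0\le\gamma_j(\lambda)\le(\tau+\varepsilon_0)/u_0\} \]
are compact intervals in $(0,\infty)$, so $\kappa\coloneqq\min_j\min_{J_j}|\gamma_j'|>0$. For $0<\varepsilon<\varepsilon_0$, let $\Phi$ be the convolution of $(\cdot-\tau)_+$ with a smooth probability density supported in $[-\varepsilon,\varepsilon]$. We apply Proposition~\ref{prop:formula} with this $\Phi$ and with $w=1$, so that $B_j=0$.

\medskip
\noindent\textbf{Step 1.} \emph{Integration in $\lambda$.} We claim that
\begin{equation}\label{eq:step1}
\int_0^\infty A_j\dd\lambda\ge\kappa\,\Gamma_j\qquad\text{at every point $(t,z)$ with $u(t,z)\ge u_0$.}
\end{equation}
At such a point, \eqref{eq:gamma} gives $u_0\gamma_j(\lambda)\le Q\le\gamma_j(\lambda)$. Suppose that $\Phi''(Q)\ne0$. Then $|Q-\tau|\le\varepsilon_0$, hence $\lambda\in J_j$ and $\delta_jS^{j,\lambda}\ge\kappa\Pi_0$. In particular $U\ge\kappa u>0$. For $\beta\in\C$, we convolve both sides of $\delta_jS^{j,\lambda}\ge\kappa\Pi_0$ with the positive operator $(a_j-\beta)T_t(a_j-\beta)^*$ and obtain
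\[ Z-2\re(\bar\beta Y)+|\beta|^2U\ge\kappa\big(Z_j^0-2\re(\bar\beta Y_j^0)+|\beta|^2u\big)\ge\kappa\,\frac{\Gamma_j}{u}\ge\kappa\,\Gamma_j. \]
The choice $\beta=Y/U$ yields $UZ-|Y|^2\ge\kappa\,\Gamma_jU$. Since $U=-\partial Q/\partial\lambda$, it follows that
\[ \int_0^\infty A_j\dd\lambda\ge\kappa\,\Gamma_j\int_0^\infty\Phi''(Q)\,U\dd\lambda=\kappa\,\Gamma_j\,\Phi'(T_t\star S). \]
Finally, $T_t\star S\ge u_0s_0>\tau+\varepsilon$ at our point, so $\Phi'(T_t\star S)=1$. This proves \eqref{eq:step1}.

\medskip
\noindent\textbf{Step 2.} \emph{Integration in $z$.} Put $\mu_0=(1+u_0)/2$. Let $K$ be the centered ball of radius $(1-u_0)/(2\sqrt\pi)$, and let $c_K=\int_Ke^{-2\pi|z|^2}\dd z$. If $\mu(t)\ge\mu_0$, then $u(t,\cdot)\ge u_0$ on $z_t+K$ by \eqref{eq:lip}. For almost every such $t$, the bound \eqref{eq:step1} and Lemmas~\ref{lem:mean} and~\ref{lem:max} give
\[ \sum_j\int_{\rdd}\int_0^\infty A_j\dd\lambda\dd z\ge\kappa\sum_j\int_{z_t+K}\Gamma_j\dd z\ge\kappa c_K\,\mu(t)\mu'(t)\ge\kappa c_K\mu_0\,\mu'(t). \]

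\noindent\textbf{Step 3.} \emph{Integration in $t$.} Since $\mu$ increases from $M(T)$ to $1$,
\[ \int_{\{\mu\ge\mu_0\}}\mu'(t)\dd t=1-\max\{M(T),\mu_0\}\ge(1-\mu_0)\big(1-M(T)\big). \]
Thus \eqref{eq:formula} gives
\[ \int_{\rdd}\big(\Phi(q_S)-\Phi(T\star S)\big)\dd z\ge\kappa c_K\mu_0(1-\mu_0)\big(1-M(T)\big). \]
The constant is independent of $L$ and $\varepsilon$. Letting $\varepsilon\to0$ completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:FK}--\ref{thm:stability}}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $\Phi'$ be the right derivative of $\Phi$, and let $\omega$ be the positive measure $\mathrm d\Phi'$ on $(0,s_0)$. Recall that $T\star S$ and $q_S$ take values in $[0,s_0]$ and that both have integral $\tr S$. If $\Phi$ is nondecreasing, we use the representation
\[ \Phi(v)=\Phi'(0)\,v+\int_{(0,s_0)}(v-\tau)_+\dd\omega(\tau), \]
in which all terms are nonnegative. If $S$ is trace class, we fix $\tau_0\in(0,s_0)$ and use instead
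\[ \Phi(v)=\Phi'(\tau_0)\,v+\int_{(\tau_0,s_0)}(v-\tau)_+\dd\omega(\tau)-\int_{(0,\tau_0]}\big(v-(v-\tau)_+\big)\dd\omega(\tau). \]
Here the first two terms are bounded by a multiple of $v$, and the last integrand is nonnegative. In both cases, Tonelli's theorem and the inequality $\defi_\tau(T)\ge0$ give \eqref{eq:convex}. If the right-hand side of \eqref{eq:convex} is finite, the difference of the two sides equals
\[ \int_{(0,s_0)}\defi_\tau(T)\dd\omega(\tau). \]
If $\Phi$ is not linear, then $\omega\ne0$, and by Proposition~\ref{prop:hinge} this difference vanishes only if $M(T)=1$. By \eqref{eq:fidelity} this means that $T=\alpha_{z_0}(\Pi_0)$ for some $z_0$. The converse follows from \eqref{eq:young}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
Write $\Omega_m=\{q_S>\tau\}$, $Q=T\star S$ and $\Delta=\int_{\Omega_m}q_S^p\dd z-\int_\Omega Q^p\dd z$. Since $|\Omega|=|\Omega_m|$,
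\[ \Delta=\int_{\rdd}\big((q_S^p-\tau^p)_+-(Q^p-\tau^p)_+\big)\dd z+\int_{\Omega\,\triangle\,\{Q>\tau\}}|Q^p-\tau^p|\dd z. \]
For $v\ge0$ we have $|v^p-\tau^p|\ge\tau^{p-1}|v-\tau|$ and
\[ (v^p-\tau^p)_+=p\tau^{p-1}(v-\tau)_++p(p-1)\int_\tau^\infty(v-\sigma)_+\,\sigma^{p-2}\dd\sigma. \]
Proposition~\ref{prop:hinge} therefore gives
\begin{equation}\label{eq:twoterms}
\Delta\ge p\tau^{p-1}c_\tau\big(1-M(T)\big)+\tau^{p-1}\int_{\Omega\,\triangle\,\{Q>\tau\}}|Q-\tau|\dd z\ge0.
\end{equation}
Let $z_0$ be a maximum point of $T\star\Pi_0$. Translating $T$ and $\Omega$, we may assume that $z_0=0$. By \eqref{eq:fidelity}, \eqref{eq:young} and \eqref{eq:twoterms}, there is $C_1=C_1(S,p,m)>0$ such that
\[ \|T-\Pi_0\|_{\cS^1}\le C_1\sqrt\Delta,\qquad \|Q-q_S\|_{L^\infty}\le C_1\sqrt\Delta. \]

It remains to estimate the symmetric difference. By Lemma~\ref{lem:profile}, $\tau$ is a regular value of $q_S$, and the nearby level sets are compact. So there are $h_0,C_2>0$ with $|\{|q_S-\tau|\le2h\}|\le C_2h$ for $0<h\le h_0$. If $C_1\sqrt\Delta\ge h_0$, the trivial bound $|\Omega\,\triangle\,\Omega_m|\le2m$ suffices. Otherwise, take $C_1\sqrt\Delta<h\le h_0$. At a point of $\Omega\,\triangle\,\Omega_m$ where $|q_S-\tau|>2h$, the number $Q-\tau$ has the sign of $q_S-\tau$ and modulus at least $h$. Such a point belongs to $\Omega\,\triangle\,\{Q>\tau\}$, so \eqref{eq:twoterms} yields
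\[ |\Omega\,\triangle\,\Omega_m|\le C_2h+\frac{\Delta}{\tau^{p-1}h}. \]
Letting $h\downarrow C_1\sqrt\Delta$, we find that $|\Omega\,\triangle\,\Omega_m|$ is at most a constant times $\sqrt\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FK}]
Theorem~\ref{thm:stability} with $T=f\otimes f$ gives \eqref{eq:FK}, and it shows that equality forces $f\otimes f=\alpha_{z_0}(\Pi_0)$ and $|\Omega\,\triangle\,(z_0+\Omega_m)|=0$. These pairs give equality by \eqref{eq:young}. The last assertion follows from Lemma~\ref{lem:profile}, once we apply Theorem~\ref{thm:stability} to a maximizing sequence for $\Lambda_{p,\Omega}(S)$: if $\Lambda_{p,\Omega}(S)=\|q_S\|_{L^p(\Omega_m)}$, then $\inf_{z_0}|\Omega\,\triangle\,(z_0+\Omega_m)|=0$. This infimum is attained, since the function being minimized is continuous and tends to $2m$ at infinity.
\end{proof}

\begin{remark}\label{rem:sharp}
Both exponents in Theorem~\ref{thm:stability} are optimal. First take $\Omega=\Omega_m$ and $f=(\phi_0+\varepsilon\phi_{2e_1})/\sqrt{1+\varepsilon^2}$. For small $\varepsilon$ we have $M(f\otimes f)=(1+\varepsilon^2)^{-1}$, so the distance from the Gaussians is of order $\varepsilon$. The term of $Q_Sf$ that is linear in $\varepsilon$ has mean zero under rotations of $\zeta_1$. By the convexity of $v^p$, it follows that $\Delta=O(\varepsilon^2)$.

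Next take $f=\phi_0$, and form $\Omega$ from $\Omega_m$ by replacing the shell $\{\tau<q_S<\tau+\varepsilon\}$ with a shell $\{\tau-\varepsilon'<q_S<\tau\}$ of the same measure. Then $\Delta=O(\varepsilon^2)$, while $|\Omega\,\triangle\,(z_0+\Omega_m)|$ is at least a constant times $\varepsilon$ for every $z_0$.
\end{remark}

\section{Optimizers on a prescribed domain}\label{sec:Reinhardt}

We now use the terms $B_j$ in \eqref{eq:formula}, which account for the boundary of the domain.

\begin{proof}[Proof of Theorem~\ref{thm:Reinhardt}]
Since $|\Omega|<\infty$, by \eqref{eq:young} it suffices to consider $T\in\D_L$, with a constant independent of $L$. Write $\Omega=\{z:r(z)\in E\}$. The set $E\subset[0,\infty)^d$ has measure $|\Omega|$, and it contains the box $\prod_j[0,r_j]$ whenever it contains $r$. In particular, it contains a cube $[0,4b]^d$ with $b>0$.

\medskip
\noindent\textbf{Step 1.} \emph{Regularization.} Let $\psi$ be a smooth probability density supported in $(0,1)^d$, and let $0<\eta\le b$. The weight
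\[ w(r)=\int_{\rd}\chi_E(r+\eta y)\,\psi(y)\dd y \]
is smooth and nonincreasing in each variable on $[0,\infty)^d$, and it tends to $\chi_E$ in $L^1([0,\infty)^d)$ as $\eta\to0$. Put $\ell=|E|\,b^{1-d}$ and $K=\{z:r(z)\in[b,2b]^d\}$. For $z\in K$ we have $w(r+\lambda e_j)=1$ if $\lambda\le b$. We also have $w(r+\lambda e_j)=0$ if $\lambda\ge\ell$, since otherwise $E$ would contain a box of volume larger than $|E|$. Hence
\begin{equation}\label{eq:prob}
-\int_b^\ell w_j(r+\lambda e_j)\dd\lambda=1,\qquad z\in K.
\end{equation}
Next, let $\theta$ be smooth and nondecreasing, with $\theta=0$ on $(-\infty,1]$ and $\theta=1$ on $[2,\infty)$. For $\varepsilon>0$, the function
\[ \Phi(v)=\int_0^{v_+}\theta(\sigma/\varepsilon)\,p\sigma^{p-1}\dd\sigma \]
is admissible in Proposition~\ref{prop:formula}, and it tends to $v^p$ uniformly on $[0,s_0]$ as $\varepsilon\to0$.

\medskip
\noindent\textbf{Step 2.} \emph{The boundary terms.} We use the notation of Section~\ref{sec:FK} and set $\rho(t)=u(t,0)=\langle T_t\phi_0,\phi_0\rangle$. By \eqref{eq:husimi},
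\[ \rho'(t)=\sum_jZ_j^0(t,0)\ge0, \]
and $\rho(t)\to1$ by \eqref{eq:limit}. Define the positive constants
\[ u_1=\tfrac12e^{-2bd},\qquad \rho_1=1-\tfrac14u_1^2,\qquad v_1=u_1\min_j\gamma_j(\ell),\qquad \kappa_1=\min_j\min_{[b,\ell]}|\gamma_j'|. \]
Suppose that $\rho(t)\ge\rho_1$. By \eqref{eq:young} and \eqref{eq:fidelity} we have $|u(t,z)-e^{-\pi|z|^2}|\le u_1$, so $u\ge u_1$ on $K$. For $z\in K$ and $\lambda\in[b,\ell]$, the bounds \eqref{eq:gamma} then give $Q\ge v_1$ and $Z\ge\kappa_1Z_j^0$. If $2\varepsilon\le v_1$, it follows that $\Phi'(Q)\ge pv_1^{p-1}$. Using \eqref{eq:prob} and Lemma~\ref{lem:mean}, we find
\[ \sum_j\int_{\rdd}\int_0^\infty B_j\dd\lambda\dd z\ge pv_1^{p-1}\kappa_1\sum_j\int_KZ_j^0\dd z\ge c_1\rho'(t), \]
where $c_1=pv_1^{p-1}\kappa_1\int_Ke^{-\pi|z|^2}\dd z$.

\medskip
\noindent\textbf{Step 3.} \emph{Conclusion.} We integrate over $\{t:\rho(t)\ge\rho_1\}$ and discard the terms $A_j\ge0$ in \eqref{eq:formula}. This gives
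\[ \int_{\rdd}w(r)\big(\Phi(q_S)-\Phi(T\star S)\big)\dd z\ge c_1\big(1-\max\{\rho(0),\rho_1\}\big)\ge c_1(1-\rho_1)\big(1-\langle T\phi_0,\phi_0\rangle\big). \]
The constant does not depend on $L$, $\varepsilon$ or $\eta$. We conclude by letting $\varepsilon\to0$ and then $\eta\to0$.
\end{proof}

\section{Applications and limitations}\label{sec:examples}

\subsection{Mixed-state localization operators}
The convolution of a function with an operator is the weak integral $F\star S=\int F(z)\alpha_z(S)\dd z$. For $F=\chi_\Omega$ this is the mixed-state localization operator of \cite{LS19}, whose norm is $\Lambda_{1,\Omega}(S)$ when $S\ge0$. The next result is known for $S=\Pi_0$ \cite{NT23}. We write $F^*$ for the decreasing rearrangement of $|F|$ on $(0,\infty)$.

\begin{corollary}\label{cor:localization}
Let $S$ be passive, and let $F$ be a measurable function such that $\{|F|>\sigma\}$ has finite measure for all $\sigma>0$. Then
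\[ \|F\star S\|_\cB\le\int_0^\infty F^*(m)\,q_S^*(m)\dd m \]
whenever the right-hand side is finite. Equality holds if $F$ is a nonnegative nondecreasing function of $q_S$. In particular, if $1<p<\infty$ and $q_S\in L^{p'}$, the best constant in $\|F\star S\|_\cB\le C\|F\|_{L^p}$ is $C=\|q_S\|_{L^{p'}}$.
\end{corollary}

\begin{proof}
Applying \eqref{eq:FK} with exponent $1$ to the sets $\{|F|>\sigma\}$ and integrating in $\sigma$, we get $\int|F|\,Q_Sf\dd z\le\int_0^\infty F^*q_S^*\dd m$ for every unit vector $f$. Since $S\ge0$, we have $|\langle\alpha_z(S)f,g\rangle|^2\le Q_Sf(z)\,Q_Sg(z)$, and the norm bound follows from the Cauchy--Schwarz inequality. The equality case is seen by taking $f=g=\phi_0$. The last assertion follows from H\"older's inequality and the choice $F=q_S^{p'-1}$.
\end{proof}

\subsection{Examples}
Besides the spectrogram, two families of compact windows are singled out in \cite{ST}. We describe their optimizers.

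\begin{example}[Gaussian smoothing of the Wigner distribution]\label{ex:gauss}
Let $g_\Sigma$ be the centered Gaussian probability density on $\rdd$ with covariance matrix $\Sigma>0$. By Williamson's theorem and the symplectic covariance of the Wigner distribution \cite{Folland}, a linear symplectic change of variables reduces $Wf*g_\Sigma$ to the case in which $x_j$ and $\xi_j$ are independent, both with variance $(2E_j+1)/(4\pi)$, where $E_j>-1/2$. By Mehler's formula the window is then diagonal, with
\[ s_k=\prod_j\frac{E_j^{k_j}}{(E_j+1)^{k_j+1}},\qquad q_S=\prod_j\frac{e^{-r_j/(E_j+1)}}{E_j+1}. \]
It is positive exactly when all $E_j\ge0$, and in that case it is passive. The optimal sets are then the translates of the ellipsoids $\{\sum_jr_j/(E_j+1)<c\}$. For these windows the inequality \eqref{eq:convex} also follows from \cite{GHM}.

If some $E_j$ is negative, then $Q_S\phi_{e_j}(0)<0$. Since $Q_S\phi_{e_j}$ has integral one, its $L^1$ norm exceeds one. On the other hand, $\|Q_Sf\|_{L^1}=1$ for every normalized Gaussian function $f$. So for $p=1$ Gaussians are not optimal among sets of large measure. Within this family, therefore, Gaussians are optimal for all $p$ and all measures if and only if the reduced window is passive.
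\end{example}

\begin{example}[Smoothed spectrograms]
Let $0\ne F\in L^{p_0}(\rdd)$, $1\le p_0<\infty$, have the form $F=G(r)$, where $G\ge0$ is nonincreasing in each variable. Then $F*|V_{\phi_0}f|^2=Q_Sf$, where $S=F\star\Pi_0$ is compact and diagonal, with eigenvalues
\[ s_k=\int_{[0,\infty)^d}G(r)\,e^{-|r|}\frac{r^k}{k!}\dd r. \]
The gamma distributions increase stochastically with their shape parameter, so $S$ is passive and all our theorems apply.
\end{example}

\subsection{Windows that are not covered}
Passivity cannot be replaced by positivity in Theorem~\ref{thm:FK}. For $d=1$ and $S=\phi_1\otimes\phi_1$ we have $Q_S\phi_0\le e^{-1}$, while $Q_S\phi_1(0)=1$, so $\phi_0$ is not optimal on small sets. We do not claim that passivity is necessary, and we have no characterization of all the windows for which Gaussians are optimal.

The Wigner window $2^d\sum_k(-1)^{|k|}\phi_k\otimes\phi_k$ is diagonal, but its differences $\delta_jS$ change sign, so the Cauchy--Schwarz step in Lemma~\ref{lem:structure} is not available. In particular, our results do not decide whether Gaussians maximize the $L^p$ norm of the Wigner distribution, or of the ambiguity function, on every centered ball for all $p>2$.

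\end{document}
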